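\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\eps{\epsilon}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\la{\lambda}
\def\si{\sigma}
\def\Om{\Omega}
\def\geo{\partial_{\infty}}
\def\<{\langle}
\def\>{\rangle}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cone{\operatorname{cone}}
\def\Isom{\operatorname{Isom}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{conj}{Conjecture}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title{Free subgroups of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

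\begin{abstract}
We prove the Weak Tits Alternative for CAT(0) groups: a group which acts geometrically on a CAT(0) space is virtually abelian or contains a non-abelian free group. The space need not be geodesically complete or polyhedral, and there is no condition on its flats or its geodesic flow. The proof studies directions tangent to minimal invariant sets, which resemble the horizontal directions of Stadler's work on higher rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Tits showed that a finitely generated linear group is virtually solvable or contains a non-abelian free group \cite{Tits}. It is a long-standing question whether nonpositive curvature enforces the same alternative \cite[Question~2.8]{Bes}. This paper is about its most basic form. An isometric action is \emph{geometric} if it is properly discontinuous and cocompact.

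\begin{conj}[Weak Tits Alternative]
A group which acts geometrically on a CAT(0) space is virtually abelian or contains a non-abelian free group.
\end{conj}

By Adams--Ballmann, such a group is virtually abelian or non-amenable \cite{AB}. Free subgroups have been found in the presence of a rank 1 isometry \cite[Chapter~III]{Ba}, for Hadamard manifolds \cite{BE}, for cube complexes \cite{SW} and for 2-dimensional complexes \cite{BB,OP}. Beyond manifolds and complexes, the closest results are due to Stadler, who deduces them from rank rigidity. He treats geodesically complete spaces without 3-flats in \cite{StIII}. In arbitrary rank he proved the following.

\begin{thm}[{\cite[Theorem~E]{Stsym}}]
Let $\Ga$ act geometrically on a locally compact CAT(0) space $X$. Suppose that $X$ is geodesically complete, that $\Ga$ satisfies the duality condition, and that $X$ contains a $\Ga$-periodic Morse flat. Then $\Ga$ is virtually abelian or contains a non-abelian free group.
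\end{thm}

We remove all three hypotheses.

\begin{mainthm}
Let $\Ga$ act geometrically on a locally compact CAT(0) space. Then $\Ga$ is virtually abelian or contains a non-abelian free group.
\end{mainthm}

Discreteness enters only at the very end. The Main Theorem is a consequence of the following.

\begin{introthm}\label{thm_A}
Let $G$ be any group of isometries acting cocompactly on an unbounded locally compact CAT(0) space $X$. Then $G$ contains a non-abelian free group, or $G$ fixes a point of $\geo X$, or $X$ lies in a bounded neighborhood of the parallel set of a line.
\end{introthm}

Call a non-empty closed $G$-invariant set $M\subset\geo X$ \emph{proximal} if every finite subset of $M$ can be moved by $G$ into every non-empty open subset of $M$. The geometric core of the paper is this.

\begin{introthm}\label{thm_B}
In the setting of Theorem~\ref{thm_A}, every proximal set $M$ contains a point which is isolated in $M$ with respect to the Tits metric.
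\end{introthm}

We do not prove rank rigidity, and we make no claim about subgroups of $\Ga$ which fail to be cocompact.

\subsection{Strategy}
Standard dynamics provides a proximal set unless $X$ essentially splits off a line. An isolated point in it allows us to play ping-pong. So the issue is Theorem~\ref{thm_B}.

Our argument has a parallel in \cite{StII}, whose term ``horizontal'' we borrow. There, the direction from a point $\xi$ to a nearest point in a closed symmetric set is \emph{horizontal}: it continues to every antipode of $\xi$, so that every line asymptotic to $\xi$ lies in a flat in this direction \cite[Lemma~3.17]{StII}. Horizontal segments appear in full length from every point of $X$ \cite[Corollary~3.9]{StII}. Hence no sequence of isometries can compress them.

A general CAT(0) group offers no symmetric set to start from. We work with a proximal set $M$ instead, and with directions \emph{tangent} to $M$. If $M$ has no isolated points, then a generic point of $M$ has tangent directions, and we show that they are horizontal. Limits of their Busemann functions give ``horizontal functions'' at all points of $M$. Next we differentiate Busemann functions along suitable curves in $M$. Two opposite directions along such a curve behave like a symmetric set in the transverse space. An antipode estimate in the spirit of \cite[Lemma~3.7]{StII} then shows that the derivative is almost horizontal.

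It remains to see that an almost horizontal curve cannot be compressed, as proximality would require. This is quick if the tangent directions have a preferred center. Otherwise we observe a whole family of curves from an almost periodic line and use a degree argument.

Several tools come from earlier work. Limit operators, incompressible sets and folding are due to Guralnik--Swenson \cite{GS}, building on Papasoglu--Swenson \cite{PS}. Ricks used folded spheres to measure distances to invariant sets \cite{Ri}. Generic parallel sets, their mutual embeddings, and the tilting of a line inside its parallel set appear in Ontaneda--Ricks \cite{OR}. The transverse space is taken from Leeb \cite{Leeb}.

\subsection{Organization}
Section~\ref{sec_pre} fixes notation and collects general lemmas. In Section~\ref{sec_prox} we construct proximal sets and obtain free groups from isolated points. Section~\ref{sec_hor} shows that generic tangent directions are horizontal. In Section~\ref{sec_curves} we differentiate along curves and treat the case of a preferred center. Section~\ref{sec_bal} handles the remaining case. The main results are deduced in Section~\ref{sec_final}.

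\section{Preliminaries}\label{sec_pre}

General references are \cite{Ba,BH}. Until Section~\ref{sec_final}, $X$ is an unbounded, complete, locally compact CAT(0) space with base point $o$, and $G$ is a cocompact group of isometries. Limits of sequences are taken along a non-principal ultrafilter when necessary.

\subsection{Busemann functions}
We write $|x,y|$ for distances in $X$ and $|\xi,\zeta|\in[0,\pi]$ for the Tits angle. In $\geo X$, \emph{topological notions refer to the cone topology and metric notions to the Tits angle}. The word ``isolated'' is meant in the metric sense.

The Tits angle is lower semicontinuous and dominates a metric for the cone topology. Hence the 1-Lipschitz curves $[0,1]\to\geo X$ form a compact space. Also, every non-empty open subset of a closed set contains, for some $r>0$, the closed $r$-neighborhood of a smaller non-empty open subset.

Busemann functions $b_\zeta$, and functions derived from them, are considered up to additive constants. At a point $x$ of a geodesic $c$, the right derivative of $b_\zeta\circ c$ is $-\cos\angle_x(\dot c,\zeta)$. We use the following consequences without comment.
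\begin{itemize}
\item The function $b_\zeta-b_\xi$ is $|\xi,\zeta|$-Lipschitz.
\item Along a ray to $\xi$, the slope of $b_\zeta$ increases to $-\cos|\xi,\zeta|$.
\item If $b_\zeta$ is affine on a segment, ray or line, then the rays from its points to $\zeta$ sweep out a flat half-strip, sector or half-plane, possibly degenerate \cite[II.9.3]{BH}.
\end{itemize}
More generally, if $b_\zeta$ is affine on a flat convex set, then the rays from this set to $\zeta$ sweep out a flat convex set. Indeed, any two of their points lie in a flat half-strip, where the distance is given by the Euclidean formula.

Let $c$ be a line which \emph{ends at} $\xi$, meaning $c(+\infty)=\xi$. Its parallel set splits as $P(c)=\R\times Y_c$, and $\geo P(c)$ is the suspension of $\geo Y_c$. We write $(t,e)\in\geo P(c)$ for the point at distance $t$ from $\xi$ in the direction $e\in\geo Y_c$. On $P(c)$ its Busemann function is $\cos t\cdot b_\xi+\sin t\cdot b_e$.

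A point $e\in\geo Y_c$ is \emph{affine} if $b_e$ is affine on $Y_c$. Equivalently, any two rays to $e$ have constant distance. In this case $\angle_y(e,e')=|e,e'|$ for all $y$ and $e'$, and $|e,\cdot|$ is continuous. By the above, a set $K$ of affine points is isometric to a subset of a Euclidean unit sphere, and the rays from any $y\in Y_c$ to $K$ span a copy of the convex cone $\cone(K)$. Its dimension is finite because $X$ is cocompact.

\begin{lem}\label{lem_quad}
Let two rays in a CAT(0) space start at $x$ and $y$ and have endpoints at distance at most $\delta\leq\frac14$. Let $f,h$ be 1-Lipschitz functions on their union which decrease along both rays with speed at least $1-\delta$. Then
\[|(f-h)(x)-(f-h)(y)|\leq5\sqrt\delta\,|x,y|.\]
\end{lem}

\begin{proof}
Put $d=|x,y|$ and $S=d/\sqrt\delta$, and let $x',y'$ be the points at time $S$. Then $|x',y'|\leq d+\delta S$ and
\[|x,y'|\geq(1-\delta)S+f(x)-f(y),\qquad |y,x'|\geq(1-\delta)S+h(y)-h(x).\]
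Insert this into the quadrilateral inequality
\[|x,y'|^2+|y,x'|^2\leq d^2+|x',y'|^2+2S^2.\]
This gives one of the two bounds. For the other, exchange $f$ and $h$.
\end{proof}

The next theorem is our substitute for geodesic completeness.

\begin{thm}[\cite{GO}]
There is a constant $C\geq1$ such that for all $x,y\in X$ some ray starting at $y$ passes within distance $C$ of $x$.
\end{thm}

We fix this constant. Letting $y$ run out along a ray, we find for all $x\in X$ and $\xi\in\geo X$ a line $c$ ending at $\xi$ with $|c(0),x|\leq C$.

\subsection{Dynamics at infinity}
Let $\cT$ be the pointwise closure of $G$ among the self-maps of $\geo X$. This is a compact semigroup. Its elements are 1-Lipschitz and preserve closed invariant sets.

To \emph{pull} along a ray $\rho$ to $\xi$, choose $t_k\to\infty$ and $g_k\in G$ with $g_k\rho(t_k)$ bounded. Then $g_k\rho(t_k+\cdot)$ converges to a line $\ell$, and $g_k$ converges to some $T\in\cT$. For every $\zeta$, the function $b_{T\zeta}$ has constant slope $-\cos|\xi,\zeta|$ along $\ell$. So $T$ maps $\geo X$ to $\geo P(\ell)$ and preserves distances from $\xi$.

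The ray from any $x\in X$ to $\xi$ yields in the same way a line parallel to $\ell$, that is, a point $p_\xi(x)\in Y_\ell$. The \emph{transverse distance}
\[d_\xi(x,y):=|p_\xi(x),p_\xi(y)|\]
is the infimal distance between the rays $x\xi$ and $y\xi$. Thus it is independent of choices and upper semicontinuous in $(\xi,x,y)$. If $c$ ends at $\xi$, then $p_\xi$ embeds $Y_c$ isometrically, and $T(t,e)=(t,p_\xi e)$.

A function $f$ is \emph{$\xi$-transverse} if it is 1-Lipschitz and constant along rays to $\xi$. Then $|f(x)-f(y)|\leq d_\xi(x,y)$, and the map $(b_\xi,f):X\to\R^2$ is 1-Lipschitz. If $|\xi,\zeta_j|\leq t_j\to0$, then every limit of $(b_{\zeta_j}-b_\xi)/t_j$ is $\xi$-transverse.

\begin{lem}\label{lem_sector}
Suppose the rays from $x_0$ to $\xi$ and $\zeta$ bound a flat sector of angle $t\in(0,\pi)$. Let $e$ be the endpoint of its image under $p_\xi$. With all functions normalized to vanish at $x_0$,
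\[b_\zeta\geq\cos t\cdot b_\xi+\sin t\cdot b_e\circ p_\xi\quad\text{on }X.\]
\end{lem}

\begin{proof}
The function $b_\zeta-\cos t\cdot b_\xi$ is non-increasing along all rays to $\xi$ and vanishes on $x_0\xi$. After pulling, it converges on $P(\ell)$ to $\sin t\cdot b_e$.
\end{proof}

\begin{lem}[$\pi$-convergence \cite{PS}]\label{lem_pi}
If $g_k^{\pm1}o\to\omega^\pm$, $\zeta_k\to\zeta$ and $g_k\zeta_k\to\zeta'$, then $|\zeta,\omega^-|+|\zeta',\omega^+|\leq\pi$.
\end{lem}

\begin{proof}
The average slopes of $b_{\zeta_k}$ from $o$ to $g_k^{-1}o$ and of $b_{g_k\zeta_k}$ from $o$ to $g_ko$ add up to zero. By convexity, their limits are at least $-\cos|\zeta,\omega^-|$ and $-\cos|\zeta',\omega^+|$.
\end{proof}

Let $n$ be the maximal dimension of a flat in $X$. Choose a minimal non-empty closed set $\cE$ of isometric embeddings $\R^n\to X$ which is invariant under $G$ and under translations of $\R^n$. Fix $E\in\cE$ and identify its boundary $\si$ with the unit sphere in $\R^n$. We need a version of the folding lemma of \cite{GS}.

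\begin{lem}\label{lem_fold}
For every $w\in\si$ there exist
\begin{enumerate}
\item a retraction $T_w\in\cT$ of $\geo X$ onto $\si$ which preserves distances from $w$;
\item elements $g_k\in G$ with $g_k^{\pm1}o\to\pm w$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Extend $w$ to an orthonormal basis. Pull along $E(\R_+w)$, then along the second basis vector in the limit flat, and so on. Finally return to $E$ by minimality. The composition $T_w$ fixes $\si$ pointwise. For every $\zeta$, the function $b_{T_w\zeta}\circ E$ is affine, with slope $-\cos|\zeta,w|$ in the direction $w$. If $T_w\zeta\notin\si$, we obtain a flat half-space of dimension $n+1$, and by cocompactness an $(n+1)$-flat.

(2) By minimality and compactness there is $D_k$ with the following property. Every ball of radius $D_k$ in $\R^n$ contains a point $a$ such that some $g^{-1}E(a+\cdot)$ is $\frac1k$-close to $E$ on the $k$-ball. Apply this to the ball centered at $k(D_k+k)w$.
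\end{proof}

\subsection{Generic points and curves}
An upper semicontinuous function on a compact metric space is continuous on a residual set. We also use the set-valued version due to Fort \cite{Fort}. Let $\xi\mapsto S(\xi)$ be a map with closed graph from a compact metric space to the subsets of another one. Then for all $\xi$ in a residual set the map is \emph{continuous at $\xi$}: whenever $\xi_k\to\xi$, every point of $S(\xi)$ is a limit of points of $S(\xi_k)$.

Curves will be produced by Euler's polygon method.

\begin{lem}\label{lem_euler}
Let $A\subset\geo X$ be closed, $\varphi:A\to\R$ continuous, $\xi\in A$ and $t,\kappa>0$. Suppose that for every $\zeta\in A$ with $|\xi,\zeta|\leq t$ there are points $\zeta'\in A$ at arbitrarily small positive distance from $\zeta$ with $\varphi(\zeta')-\varphi(\zeta)\geq\kappa|\zeta,\zeta'|$. Then there is a 1-Lipschitz curve $\ga:[0,t]\to A$ starting at $\xi$ along which $\varphi$ grows with speed at least $\kappa$.
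\end{lem}

\begin{proof}
Consider maps with these properties which are defined on compact sets $0\in S\subset[0,\infty)$ with gaps of length at most $\delta$. By Zorn's lemma and completeness of the Tits metric, one of them has $\max S\geq t$. Let $\delta\to0$.
\end{proof}

\section{Proximal sets}\label{sec_prox}

\subsection{Existence}

\begin{prop}\label{prop_prox}
Either $X$ lies in the $C$-neighborhood of the parallel set of a line, or $\geo X$ contains a proximal set.
\end{prop}

\begin{proof}
Let $T_0$ be an idempotent in a minimal left ideal of $\cT$ \cite{El}, and let $\Delta$ be its image. For every $T\in\cT$ there is $T'\in\cT$ with $T'TT_0=T_0$. So every $T$ is isometric on $\Delta$. In particular, $\Delta$ embeds isometrically in $\si$. As the fixed point set of a 1-Lipschitz map, $\Delta$ is complete and $\pi$-convex.

Suppose $\Delta$ contains points $\xi,\xi'$ at distance $\pi$. Let $c$ be a line from some $\eta$ to $\xi$, and pull along $c$ towards $\eta$. Then $\pi=|T\xi,T\xi'|=\pi-|\eta,\xi'|$, so $\eta=\xi'$. Hence all lines ending at $\xi$ are parallel, and the first alternative holds.

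Otherwise, $\Delta$ is isometric to a compact convex subset of an open hemisphere and has a unique circumcenter $\nu$. Each $T_0T$ restricts to an isometry of $\Delta$ and therefore fixes $\nu$. So $T_0$ collapses the orbit closure $M=\cT\nu$ to the point $\nu$. Thus $M$ is proximal.
\end{proof}

Let $M$ be proximal and $U\subset M$ non-empty and open. Compactness of $M\times M$ and cocompactness provide a constant $D=D(U)$ such that for all $x\in X$ and $\xi,\zeta\in M$ there exists $g\in G$ with
\begin{equation}\label{eq_unif}
|go,x|\leq D\quad\text{and}\quad g^{-1}\xi,\ g^{-1}\zeta\in U.
\end{equation}

\subsection{Ping-pong}

\begin{prop}\label{prop_pingpong}
Let $M$ be a proximal set with more than one point. If $M$ has an isolated point, then $G$ contains a non-abelian free group.
\end{prop}

\begin{proof}
All balls and open sets are taken in $M$, and open sets are non-empty. No point of $M$ is open, since otherwise $M$ would be finite and hence a single point.

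\emph{Step 1. There is $r_0>0$ such that every finite union of closed $r_0$-balls can be moved into every open set.}

Let $\bar B_r(\xi)=\{\xi\}$ with $0<r<\pi$, and let $\rho$ be a ray to $\xi$. The closed sets
\[U_k=\{\zeta\in M:\ b_\zeta(\rho(k+1))-b_\zeta(\rho(k))\leq-\cos r\}\]
decrease to $\{\xi\}$. Pull along $\rho$ with $t_k=k$. Then infinitely many $g_kU_k$ contain a fixed open neighborhood $W$ of $\ell(+\infty)$. So $W$ can be moved into every open set. Choose $r_0$ and an open set $W'$ whose closed $r_0$-neighborhood lies in $W$. Finitely many centers can be moved into $W'$, and the claim follows.

We call a subset of $M$ \emph{small} if it is closed and covered by finitely many closed $r_0$-balls.

\emph{Step 2. There are points $\psi^\pm\in M$ and elements $g_k\in G$ with the following property. For every $r>0$ there are open sets $O^\pm$ such that $g_k^{\pm1}$ eventually maps each compact subset of $O^\pm$ into each neighborhood of $\bar B_r(\psi^\pm)$.}

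The set $M\cap\si$ is non-empty by Lemma~\ref{lem_fold}. Choose $w\in\si$ such that both $\pm w$ have unique nearest points $\psi^\pm$ in $M\cap\si$, at distances $d^\pm$. Almost every $w$ will do. Suppose $\zeta\in M$ and $|\zeta,w|\leq d^++\eps$. Then $T_{\psi^+}\zeta\in M\cap\si$ satisfies the same inequality. So $|\zeta,\psi^+|=|T_{\psi^+}\zeta,\psi^+|\leq r$ if $\eps$ is small. The same holds for $-w$. Take $g_k$ from Lemma~\ref{lem_fold} and put
\[O^\pm=\{\zeta\in M:\ |\zeta,\mp w|>\pi-d^\pm-\eps\}.\]
These sets are open and contain $\psi^\pm$. Lemma~\ref{lem_pi} gives the claim.

\emph{Step 3. For small sets $P,Q$ and open sets $U,V$ there is $f\in G$ with $fP\subset U$ and $f^{-1}Q\subset V$.}

First let $P$ be a point. Choose a finite set $S\subset G$ with $SU=M$ and, by Step 1, an element $h$ with $h^{-1}SQ\subset V$. If $hP\subset sU$ with $s\in S$, then $f=s^{-1}h$ works.

In general, choose $r$ and open sets $U',V'$ whose closed $r$-neighborhoods lie in $U,V$. Let $O^\pm$ correspond to $r$. By the special case there are $h_1,h_2$ with
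\[h_1\psi^+\in U',\quad h_1^{-1}Q\subset O^-,\quad h_2\psi^-\in V',\quad h_2^{-1}P\subset O^+.\]
Then $f=h_1g_kh_2^{-1}$ works for large $k$.

\emph{Step 4. Conclusion.} Let $O^\pm$ correspond to $r_0$. Set $(B_j,O_j)=(\bar B_{r_0}(\psi^+),O^-)$ for $j=1,3$ and $(B_j,O_j)=(\bar B_{r_0}(\psi^-),O^+)$ for $j=2,4$. Fix $\nu\in M$. Using Step 3, choose $f_1,\ldots,f_4$ successively such that
\[f_jB_j\subset\bigcap_{i<j}f_iO_i\setminus\{\nu\},\qquad \{\nu\}\cup\bigcup_{i<j}f_iB_i\subset f_jO_j.\]
Let $W_j$ be a compact neighborhood of $f_jB_j$ in $\bigcap_{i\neq j}f_iO_i\setminus\{\nu\}$. Put $a=f_1g_kf_2^{-1}$ and $b=f_3g_kf_4^{-1}$ for large $k$. Then $a$ maps $\nu$ and all $W_j$ with $j\neq2$ into $W_1$, while $a^{-1}$ maps $\nu$ and all $W_j$ with $j\neq1$ into $W_2$. The analogous statement holds for $b^{\pm1}$. So every non-trivial reduced word in $a,b$ moves $\nu$.
\end{proof}

\section{Horizontal directions}\label{sec_hor}

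\emph{In Sections~\ref{sec_hor}--\ref{sec_bal} we assume, for contradiction, that $M$ is a proximal set without isolated points.} For a line $c$ we put $M(c)=M\cap\geo P(c)$.

\subsection{Transport to all antipodes}
Let $\cS$ be the compact space of 1-Lipschitz curves $[0,1]\to M$. We regard points as constant curves and extend shorter curves by constants. For $\xi\in M$, $k\in\N$ and a rational piecewise linear function $\varphi\geq0$ on $[0,1]$, set
\begin{align*}
\cS_\varphi(\xi)&=\{\ga\in\cS:\ |\xi,\ga(s)|\leq\varphi(s)\text{ for all }s\},\\
\cS_{\varphi,k}(\xi)&=\{(x,\ga)\in\bar B_k(o)\times\cS_\varphi(\xi):\ \text{all }b_{\ga(s)}\text{ are affine on }x\xi\}.
\end{align*}
These countably many maps have closed graphs. \emph{We fix a point $\xi_0\in M$ at which all of them are continuous, as well as all functions $\xi\mapsto d_\xi(x,y)$ on $M$.} For the latter it suffices to consider a countable dense set of pairs $(x,y)$.

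We will use the following device twice. Let $U$ be a neighborhood of $\xi_0$ in $M$ and $c$ a line ending at $\xi_0$. By \eqref{eq_unif} there are $g_k\in G$ with $|g_ko,c(-k)|\leq D$ and $g_k^{-1}\xi_0\in U$. Rays from a bounded set to $g_k^{-1}\xi_0$ are mapped by $g_k$ to rays which converge, after a shift of parameter, to lines parallel to $c$. So a configuration which exists for all $\xi\in U$ can be \emph{transported to $c$}.

\begin{lem}\label{lem_radial}
Let $\ga\in\cS$ and let $c$ end at $\xi_0$. Then there is $\ga'\in\cS$ with image in $M(c)$ and $|\xi_0,\ga'(s)|=|\xi_0,\ga(s)|$ for all $s$.
\end{lem}

\begin{proof}
Put $r(s)=|\xi_0,\ga(s)|$ and let $\delta>0$. Choose $\varphi$ with $r\leq\varphi\leq r+\delta$. Far out on a ray to $\xi_0$ there is a point $x$ such that, for all $s$, the average slope of $b_{\ga(s)}$ on the first unit segment of $x\xi_0$ exceeds $-\cos r(s)-\delta$. By continuity, for every $\xi$ near $\xi_0$ some curve in $\cS_\varphi(\xi)$ satisfies the same inequalities on $x\xi$. By convexity they persist along the rest of this ray.

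Transport yields $\ga_\delta\in\cS_\varphi(\xi_0)$ such that $b_{\ga_\delta(s)}$ has slope at least $-\cos r(s)-\delta$ on an entire line parallel to $c$, and hence on $c$. For a limit $\ga'$ as $\delta\to0$, the function $b_{\ga'(s)}$ has constant slope $-\cos r(s)$ on $c$.
\end{proof}

\begin{lem}\label{lem_tilt}
Let $A\subset\geo X$ be closed and suppose that all functions $\zeta\mapsto d_\zeta(x,y)$ on $A$ are continuous at $\xi\in A$. Let $c$ end at $\xi$. If $(t_j,e_j)\in A\cap\geo P(c)$ with $0<t_j\to0$ and $e_j\to e$, then $e$ is affine and $|e_j,e|\to0$.
\end{lem}

\begin{proof}
For $x,y\in Y_c$, the rays $xe_j$ and $ye_j$ stay at distance at least $d_{(t_j,e_j)}(x,y)$. This tends to $d_\xi(x,y)=|x,y|$. So the rays $xe$ and $ye$ have constant distance.
\end{proof}

For a line $c$ ending at $\xi_0$, let $K(c)\subset\geo Y_c$ be the set of all limits of directions $e_j$ with $(t_j,e_j)\in M(c)$ and $0<t_j\to0$. Since $\xi_0$ is not isolated, Lemma~\ref{lem_radial} shows that $K(c)$ is non-empty. By Lemma~\ref{lem_tilt}, it consists of affine points and is compact in the Tits metric. Moreover, the direction of a point $(t,e)\in M(c)$ is Tits-close to $K(c)$ when $t$ is small. We compare directions belonging to different lines by means of a fixed map $p_{\xi_0}$.

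\begin{lem}\label{lem_exact}
Let $c,c_1,\ldots,c_N$ end at $\xi_0$. Let $\ga_i\in\cS$ be curves in $M(c_i)$ with marked points $\ga_i(s_i)=(t_i,e_i)$, where $0<t_i<\pi$. For every $\eps>0$ there are curves $\ga_i'\in\cS$ in $M(c)$, starting at $\xi_0$ whenever $\ga_i$ does, whose marked points $\ga'_i(s_i)=(t_i',e_i')$ satisfy
\[|t_i'-t_i|<\eps\quad\text{and}\quad|e_i',e_j'|>|e_i,e_j|-\eps.\]
\end{lem}

\begin{proof}
Put $x_i=c_i(0)$. Let $z_i$ be the point on the ray from $x_i$ to $\ga_i(s_i)$ at distance $R$ from $c_i$. As $R\to\infty$,
\[d_{\xi_0}(z_i,z_j)=2R\sin\tfrac12|e_i,e_j|+o(R).\]
Fix a large $R$. We use continuity of $\cS_{\varphi,k}$, with $\varphi(s)=s$ if $\ga_i$ starts at $\xi_0$. For every $\xi$ near $\xi_0$ we obtain pairs $(x_i',\ga_i')\in\cS_{\varphi,k}(\xi)$ close to $(x_i,\ga_i)$. The rays from $x_i'$ to $\xi$ and $\ga_i'(s_i)$ bound a flat sector of angle close to $t_i$. Its point $z_i'$ corresponding to $z_i$ is close to $z_i$. Hence $d_\xi(z_i',z_j')\geq d_{\xi_0}(z_i,z_j)-1$.

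Transport these sectors and curves to $c$. The curves converge to curves in $M(c)$, and the sectors converge to flat half-planes in $P(c)$. The boundary lines of these half-planes are at mutual distances at most $|x_i,x_j|+1$. The lines at height $R$ are at mutual distances at least $d_{\xi_0}(z_i,z_j)-1$. This gives the bound on the Tits angles.
\end{proof}

\begin{prop}\label{prop_K}
\begin{enumerate}
\item The set $K=K(c)$ does not depend on the line $c$ ending at $\xi_0$.
\item In Lemma~\ref{lem_exact} one can instead achieve $t_i'=t_i$ and $|e_i',Au|\geq|e_i,u|$ for all $i$ and all $u\in K$, where $A$ is an isometry of $K$.
\item For every $\eps>0$ there is $\delta>0$ such that for all $c$ ending at $\xi_0$ and all $u\in K$ there is $(t,e)\in M(c)$ with $\delta\leq t\leq\eps$ and $|e,u|\leq\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Approximate finite subsets of $K(c)\cup K(c')$ by directions of points with small $t$, and apply Lemma~\ref{lem_exact}. In the limit we obtain a map $K(c)\cup K(c')\to K(c)$ which does not decrease distances. Such a self-map of a compact metric space is a surjective isometry. Hence $K(c')\subset K(c)$.

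(2) Carry the given curves along in the argument for (1). The inequalities pass to the limit because the points of $K$ are affine.

(3) Fix a line $c_*$ ending at $\xi_0$. Choose $r\leq\eps$ such that $|e,K|\leq\frac\eps4$ for all $(t,e)\in M(c_*)$ with $0<t\leq r$. By (2), the same holds for every other line. Choose finitely many such points $(t_i,e_i)\in M(c_*)$ whose directions come $\frac\eps4$-close to each point of $K$, and move them to $c$ using (2). Given $u$, choose $i$ with $|e_i,A^{-1}u|\leq\frac\eps4$ and $u'\in K$ with $|e_i',Au'|\leq\frac\eps4$. Then $|e_i,u'|\leq\frac\eps4$, and so $|e_i',u|\leq\eps$.
\end{proof}

We identify $K$ with a spanning subset of the unit sphere in some $\R^m$, so that $\Isom(K)$ is a closed subgroup of $O(m)$.

\begin{dfn}
The set $K$ is \emph{balanced} if $\Isom(K)$ fixes no non-zero vector.
\end{dfn}

If $K$ is balanced, then every orbit has barycenter $0$, and hence $\cone(K)=\R^m$. So $Y_c$ splits off $\R^m$ for every $c$ ending at $\xi_0$. In this case we record how well directions are realized by curves. For $t\in(0,1]$ and $u\in K$ set
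\[\la_t(u)=\tfrac1t\min_\ga|\ga(t),(t,u)|,\]
where $\ga\in\cS$ runs over the curves in $M(c)$ starting at $\xi_0$. This is a 1-Lipschitz function of $u$.

\begin{lem}
If $K$ is balanced, then $\la_t$ does not depend on $c$.
\end{lem}

\begin{proof}
In Proposition~\ref{prop_K}(2), the function $u\mapsto\cos|e_i,u|-\cos|e_i',Au|$ is linear and non-negative on $K$. So it vanishes. Apply this to finitely many optimal curves for two lines $c,c'$, and pass to a limit. We obtain $A\in\Isom(K)$ with $\la_t^c\circ A\leq\min\{\la_t^c,\la_t^{c'}\}$. Since $A^{-1}$ is a limit of positive powers of $A$, we get $\la_t^c\circ A=\la_t^c$. Thus $\la_t^c\leq\la_t^{c'}$.
\end{proof}

If $K$ is balanced, let $\cA\subset\Isom(K)$ be the closed subgroup preserving all $\la_t$. Otherwise put $\cA=\Isom(K)$.

\subsection{Horizontal functions and sheets}
For $u\in K$ put $h_u=b_u\circ p_{\xi_0}$, and let $H_0=(h_u)_{u\in K}$. Every line $c$ ending at $\xi_0$ extends to an isometric embedding $F_c:\R\times\cone(K)\to P(c)$. We spread this structure over $M$ by taking limits.

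\begin{dfn}
A family $H=(h_u)_{u\in K}$ is a \emph{horizontal system at $\zeta\in M$} if $(\zeta,H)$ is a limit of pairs $(g\xi_0,H_0\circ g^{-1})$. A map $F$ is a \emph{sheet} of this system if $(\zeta,H,F)$ is a limit of triples $(g\xi_0,H_0\circ g^{-1},g\circ F_c)$. It is \emph{based} at $F(0,0)$ and has \emph{axis} $F(\cdot,0)$.
\end{dfn}

The functions $h_u$ are 1-Lipschitz and $h_u-h_{u'}$ is $|u,u'|$-Lipschitz. So horizontal systems form a compact space, and there is one at every point of $M$. Let $H$ be a horizontal system at $\zeta$, and $F$ a sheet with axis $c$. We use $F$ to identify $K$ with a subset of $\geo Y_c$. Then the following hold.

\begin{itemize}
\item[(S1)] Each $h_u$ is $\zeta$-transverse, and $h_u(F(s,y))=-\<u,y\>$ up to a constant.
\item[(S2)] $H$ has a sheet based within distance $C$ of any given point. If this point lies on a line ending at $\zeta$, the axis can be chosen parallel to that line.
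\item[(S3)] For every $u\in K$ there are $(t_j,e_j)\in M(c)$ with $0<t_j\to0$ and $|e_j,u|\to0$.
\item[(S4)] If $K$ is balanced, then for all $t$ and $u$ there is a curve $\ga\in\cS$ in $M(c)$ starting at $\zeta$ with $|\ga(t),(t,u)|\leq t\la_t(u)$.
\end{itemize}

These properties are inherited from $\xi_0$ by semicontinuity; for (S3) we use Proposition~\ref{prop_K}(3). For the second part of (S2), take sheets based near the far past of the given line, shift their parameter, and pass to a limit.

Near $\xi_0$, sheets are almost unique.

\begin{lem}\label{lem_good}
For every $R$ there is a neighborhood $U_R$ of $\xi_0$ in $M$ with the following property. If $F,F'$ are sheets at $\zeta,\zeta'\in U_R$ based in $\bar B_{2C}(o)$, then there is $A\in\cA$ with
\[d_{\zeta'}(F(0,y),F'(0,Ay))\leq5C\quad\text{for all }y\in\cone(K)\text{ with }|y|\leq R.\]
In particular, for every horizontal system $H$ at $\zeta'$ there is $A\in\cA$ such that for these $y$ and all $u\in K$,
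\begin{equation}\label{eq_good}
|h_u(F(0,y))-h_u(F(0,0))+\<u,Ay\>|\leq10C.
\end{equation}
\end{lem}

\begin{proof}
By (S3), a sheet at $\xi_0$ with axis $c$ has the form $(s,y)\mapsto F_c(s,Ay)$ with $A\in\Isom(K)$. If $K$ is balanced, (S4) gives $\la_t\circ A\leq\la_t$ for all $t$, and so $A\in\cA$. By Proposition~\ref{prop_K}(1), the first claim therefore holds for $\zeta=\zeta'=\xi_0$ with the constant $4C$. The general case follows from compactness and upper semicontinuity of the transverse distance. Then (S1) and (S2) give \eqref{eq_good}.
\end{proof}

\section{Curves in a proximal set}\label{sec_curves}

\subsection{An antipode estimate}
Let $\ga\in\cS$. For almost every $s$, the locally uniform limit
\[f_s=\lim_{r\to0}\tfrac1r\,(b_{\ga(s+r)}-b_{\ga(s)})\]
exists, since it is enough to check this on a countable dense subset of $X$. The function $f_s$ is $\ga(s)$-transverse. It is affine on $P(c)$ for every line $c$ ending at $\ga(s)$, because there the difference quotients are convex for $r>0$ and concave for $r<0$.

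We say that $\ga$ is \emph{$\delta$-flat at $s$} if $f_s$ exists and there is a flat sector whose ideal arc $r\mapsto\zeta_r$, parametrized by arc length, contains $\zeta_0=\ga(s)$ in its interior and satisfies
\[\limsup_{r\to0}|\ga(s+r),\zeta_r|/|r|\leq\delta.\]
The map $p=p_{\ga(s)}$ sends this sector onto a line with endpoints $\pm e$. Normalize all functions at the tip $x_0$. Differentiating Lemma~\ref{lem_sector} gives
\begin{equation}\label{eq_f}
f_s\geq b_e\circ p-\delta|x_0,\cdot|,\qquad -f_s\geq b_{-e}\circ p-\delta|x_0,\cdot|.
\end{equation}

Call two functions $f,h$ on $X$ \emph{$\eps$-close} if for all $x,y\in X$,
\[|(f-h)(x)-(f-h)(y)|\leq\eps|x,y|+5C.\]
The next lemma turns information along a single ray into information on all of $X$.

\begin{lem}\label{lem_anti}
For every $\eps>0$ there is $\delta\in(0,\eps)$ with the following property. Let $\ga$ be $\delta$-flat at $s$, let $H$ be a horizontal system at $\ga(s)$, and let $u\in K$. Suppose that for some line $c$ ending at $\ga(s)$ there is a ray in $Y_c$ along which $h_u$ grows with speed $1$ and $f_s$ grows with speed at least $1-\delta$. Then $f_s$ and $h_u$ are $\eps$-close.
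\end{lem}

\begin{proof}
Consider any ray in the cross section of a line ending at $\ga(s)$, and let $z$ be the endpoint of its image under $p$. The function $f_s$ has a constant slope $a$ on this ray, and \eqref{eq_f} gives
\begin{equation}\label{eq_slope}
-\cos|e,z|-\delta\leq a\leq\cos|{-e},z|+\delta.
\end{equation}
For the given ray, with endpoint $z^-$, this shows $|{-e},z^-|=O(\sqrt\delta)$.

Now take any sheet $F$ of $H$ and the ray $F(0,\R_+u)$, with endpoint $z$. The transverse function $h_u$ decreases along it with unit speed. Hence $z$ is an antipode of $z^-$, and $|{-e},z|\geq\pi-O(\sqrt\delta)$. The right inequality in \eqref{eq_slope} gives $a\leq-1+O(\delta)$. The left one then gives $|e,z|=O(\sqrt\delta)$.

So Lemma~\ref{lem_quad} applies to the images of any two such rays. It shows that $f_s-h_u$ is $O(\delta^{1/4})$-Lipschitz on the set of base points of sheets. This set is $C$-dense by (S2).
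\end{proof}

\subsection{The case of a preferred center}

\begin{prop}\label{prop_bal}
The set $K$ is balanced.
\end{prop}

\begin{proof}
Otherwise some $\cA$-orbit $\Om\subset K$ has a barycenter $\bar u\neq0$. We construct a pair of points in $M\cap\si$ which cannot be compressed.

For $\zeta\in M\cap\si$, let $V(\zeta)$ be the set of unit vectors $e\in\R^n$ such that $h_u\circ E=-\<e,\cdot\>$ for some horizontal system $H$ at $\zeta$ and some $u\in\Om$. Such a vector is orthogonal to $\zeta$. The map $V$ has closed graph. By minimality of $\cE$, neither $M\cap\si$ nor $V$ depends on the choice of $E\in\cE$.

\emph{Step 1. The sets $V(\zeta)$ are non-empty.}

It suffices to treat a dense set of points, so we may assume that Lemma~\ref{lem_tilt} applies to $\zeta$ and $A=M\cap\si$. Let $c=E(\R\zeta)$. Take a horizontal system $H$ at $\zeta$, a sheet with axis parallel to $c$, and $u\in\Om$. Let $(t_j,e_j)$ be as in (S3). Then $T_\zeta(t_j,e_j)=(t_j,w_j)$ lies in $M\cap\si$. The limit $w$ of the $w_j$ is affine in $\geo Y_c$.

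Since $\pm w$ are joined by a line and $w$ is affine, every $z\in\geo P(c)$ satisfies $|z,w|+|z,-w|=\pi$. The 1-Lipschitz map $T_\zeta$ fixes $\pm w$, so it preserves the distance from $w$ on $\geo P(c)$. Thus $|e_j,w|=|w_j,w|\to0$, and $u=w$ in $\geo Y_c$.

Therefore $h_u(E(sw))+s$ is bounded for $s\geq0$. Pull along this ray. In the limit flat, which belongs to $\cE$, the limit of $h_u$ decreases with unit speed along a whole line in the direction $w$. Being 1-Lipschitz, it equals $-\<w,\cdot\>$ on that flat. Hence $w\in V(\zeta)$.

\emph{Step 2. An almost horizontal curve.}

Let $e\in V(\zeta)$, realized by $H$ and $u$. Since $h_u$ grows with unit speed towards $-e$, we have $b_{-e}\geq-h_u$ up to a constant. So the point $(t,u)$ at infinity of a sheet has distance at least $\frac\pi2+t$ from $-e$, for small $t$. Apply $T_{-e}$ to the points from (S3). We obtain $\zeta_j\in M\cap\si$ with $|\zeta,\zeta_j|\leq t_j$ and $\<\zeta_j,e\>\geq t_j-o(t_j)$.

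Let $\zeta_0$ be a point of continuity of $V$ and let $e_0\in V(\zeta_0)$. For all $\zeta$ near $\zeta_0$, the set $V(\zeta)$ contains a vector close to $e_0$. We apply Lemma~\ref{lem_euler} to $\varphi=\<\cdot,e_0\>$. For small $t$ it gives a 1-Lipschitz curve $\ga:[0,t]\to M\cap\si$ whose velocity is almost everywhere as close to $e_0$ as we please.

Note that $f_s\circ E=-\<\dot\ga(s),\cdot\>$. So Lemma~\ref{lem_anti} applies to the ray $E(-\R_+e)$, where $e\in V(\ga(s))$ is close to $e_0$. Thus, given $\eps$, the following holds for small $t$ and almost all $s$. The function $f_s$ is $\eps$-close to $h_u$ for some horizontal system at $\ga(s)$ and some $u\in\Om$.

\emph{Step 3. Contradiction.}

Choose $\eps=|\bar u|/4$ and $R=60C/|\bar u|$. Put $y=R\bar u/|\bar u|$, so that $\<u,Ay\>=R|\bar u|$ for all $u\in\Om$ and $A\in\cA$. Fix a sheet $F$ at $\xi_0$ based in $\bar B_C(o)$. Take $t$ so small that $U_R$ contains the $t$-neighborhood of a neighborhood $U'$ of $\xi_0$.

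Suppose $g\ga(0)\in U'$. By \eqref{eq_good}, almost every $f_s\circ g^{-1}$ drops by at least $R|\bar u|/2$ from $F(0,0)$ to $F(0,y)$. Hence $b_{g\ga(t)}-b_{g\ga(0)}$ drops by at least $tR|\bar u|/2$. But $M$ is proximal, so $g\ga(0)$ and $g\ga(t)$ can both be arbitrarily close to $\xi_0$. This is a contradiction.
\end{proof}

\section{The balanced case}\label{sec_bal}

From now on $K$ is balanced. Thus sheets are flats of dimension $m+1$.

\subsection{Almost horizontal curves}

\begin{lem}\label{lem_Om}
There are an $\cA$-orbit $\Om\subset K$ and numbers $t_j\to0$ such that $\la_{t_j}\to0$ on $\Om$.
\end{lem}

\begin{proof}
Fix a sheet $F$ at $\xi_0$ based in $\bar B_C(o)$, a direction $u\in K$ and a large $R$. The function
\[\varphi(\zeta)=\tfrac1R\big(b_\zeta(F(0,0))-b_\zeta(F(0,Ru))\big)\]
is continuous and 1-Lipschitz. For $\zeta\in U_R$, take a sheet $F'$ at $\zeta$ and $A$ as in Lemma~\ref{lem_good}. Let $\zeta_j$ be the points given by (S3) for $F'$ and $Au$. A limit of $(b_{\zeta_j}-b_\zeta)/|\zeta,\zeta_j|$ is $\zeta$-transverse and drops by $R$ from $F'(0,0)$ to $F'(0,RAu)$. So it drops by at least $R-10C$ from $F(0,0)$ to $F(0,Ru)$.

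For small $t$, Lemma~\ref{lem_euler} now yields a curve $\ga$ starting at $\xi_0$ with $|\xi_0,\ga(t)|\geq(1-11C/R)t$. By Lemma~\ref{lem_radial} we may assume that it lies in $M(c)$, where $c$ is the axis of $F$. The direction of $\ga(t)$ is Tits-close to $K$. Hence $\min_K\la_t\to0$ as $t\to0$. Let $\Om$ be the orbit of a limit of minimum points.
\end{proof}

The orbit $\Om$ is a closed submanifold of the unit sphere, possibly finite.

\begin{lem}\label{lem_curve}
For every $\eps>0$ there are $\la>0$ and a neighborhood $U$ of $\xi_0$ with the following property. Let $F$ be a sheet based in $\bar B_{2C}(o)$ with axis $c$, let $v\in\Om$ and $t\leq\la$. Let $\ga:[0,t]\to M(c)\cap U$ be a 1-Lipschitz curve starting at $c(+\infty)$ with $|\ga(t),(t,v)|\leq\la t$. Then for all $s$ outside a set of measure $\eps t$:
\begin{enumerate}
\item $\ga$ is $\eps$-flat at $s$ with respect to the half-plane spanned by $c$ and $\ga(s)$;
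\item $f_s$ is $\eps$-close to $h_u$ for some horizontal system at $\ga(s)$ and some $u\in\Om$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\delta$ from Lemma~\ref{lem_anti}, and put $R=20C/\delta$ and $U=U_R$. The functions
\[s\mapsto|\ga(0),\ga(s)|\quad\text{and}\quad s\mapsto\tfrac1R\big(b_{\ga(s)}(F(0,0))-b_{\ga(s)}(F(0,Rv))\big)\]
are 1-Lipschitz and increase by at least $(1-2\la)t$. So outside a set of measure $O(\sqrt\la\,t)$, both have derivative at least $1-\sqrt\la$. By the formula for the suspension metric, the first bound makes $\ga$ $O(\la^{1/4})$-flat at $s$ with respect to the stated half-plane.

Choose a horizontal system $H$ at $\ga(s)$, a sheet $F'$ and $A$ as in Lemma~\ref{lem_good}, and put $u=Av$. By the second bound, $f_s$ drops by at least $(1-\sqrt\la)R-10C$ from $F'(0,0)$ to $F'(0,Ru)$. It is affine on $F'$. For small $\la$, Lemma~\ref{lem_anti} therefore applies to the ray $F'(0,-\R_+u)$.
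\end{proof}

\subsection{An almost periodic line}
Choose a minimal non-empty closed set of lines ending in $M$ which is invariant under $G$ and under shifts of parameter. Fix a line $c_0$ in it and put $\xi=c_0(+\infty)$. Let $\tau_T$ denote translation by $T$ in the first factor of $P(c_0)=\R\times Y_{c_0}$.

\begin{lem}\label{lem_ap}
\begin{enumerate}
\item There are $g_k\in G$ and $T_k\to\infty$ such that $g_k\circ\tau_{T_k}$ converges to the identity of $P(c_0)$.
\item Let $H_k$ be horizontal systems at points $\zeta_k$ with $|\xi,\zeta_k|\to0$, and let $S_k\geq0$. Then a subsequence of $H_k\circ\tau_{S_k}$ converges to the restriction to $P(c_0)$ of a horizontal system at $\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of limits of maps $g_k\circ\tau_{T_k}$ with $T_k\to\infty$ which fix $c_0$ pointwise. It is non-empty by minimality. Its elements are isometric self-embeddings of the proper space $P(c_0)$ with a fixed point, hence isometries. So $\Sigma$ is a compact semigroup of isometries, and therefore a group. This gives (1). It also shows that $\Sigma$ preserves the set of restrictions of horizontal systems at $\xi$.

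For (2), choose $g_k$ such that $g_k\circ\tau_{S_k}$ subconverges to an embedding $\iota:P(c_0)\to P(c_\infty)$ and $H_k\circ g_k^{-1}$ subconverges to a horizontal system $H_\infty$ at $c_\infty(+\infty)$. By minimality we can pull along $c_\infty$ with limit line $c_0$. This yields an embedding $\iota':P(c_\infty)\to P(c_0)$ and a horizontal system $H$ at $\xi$ with $H\circ\iota'=H_\infty$. The limit in question is $H_\infty\circ\iota=H\circ\iota'\circ\iota$, and $\iota'\circ\iota\in\Sigma$.
\end{proof}

We use the sequence from (1) to define $p=p_\xi:X\to Y_{c_0}$.

\subsection{A degree argument}

\begin{prop}\label{prop_notbal}
The set $K$ is not balanced.
\end{prop}

\begin{proof}
We construct a homotopy from the identity of $\Om$ to a map which is not surjective. Fix a small $\eps>0$ and put $R=C/\eps$. Constants in $O(\cdot)$ depend only on $m$. Take $\la$ and $U\subset U_R$ as in Lemma~\ref{lem_curve}. Choose $r>0$ and a neighborhood $U'$ of $\xi_0$ whose $r$-neighborhood lies in $U$.

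\emph{Step 1. A tube on which all horizontal functions are almost linear.}

Choose $g_*$ with $g_*^{-1}\xi\in U'$ and a sheet $F_*$ at $\xi$ based at a point $x_0\in\bar B_C(g_*o)$. Pulling $F_*$ by the sequence from Lemma~\ref{lem_ap}(1) gives a sheet $F$ in $P(c_0)$ with $p\circ F=p\circ F_*$. Every $\xi$-transverse function takes the same values on $F$ and on $F_*$.

Now combine \eqref{eq_good} with Lemma~\ref{lem_ap}(2). We find $t_0>0$ with the following property. If $H$ is a horizontal system at a point of $\bar B_{t_0}(\xi)$, if $u\in\Om$ and $T\geq0$, then there is $w\in\Om$ with
\begin{equation}\label{eq_tube}
|h_u(F(T,y))-h_u(F(T,0))+\<w,y\>|\leq11C\quad\text{for }|y|\leq R.
\end{equation}
We identify $\Om$ with a subset of $\geo Y_{c_0}$ by means of $F$.

\emph{Step 2. For every $v\in\Om$ there are a horizontal system $H^v$ at $\xi$ and $u(v)\in\Om$ such that}
\begin{equation}\label{eq_end}
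h^v_{u(v)}\geq b_v\circ p-2\eps|x_0,\cdot|-5C.
\end{equation}

Here all functions are normalized at $x_0$. Apply (S4) to $F_*$, $v$ and the numbers $t_j$ from Lemma~\ref{lem_Om}. For large $j$, Lemma~\ref{lem_curve} applies to the resulting curve $\ga$, after translation by $g_*^{-1}$. Choose $s\in[t_j/2,t_j]$ outside the exceptional set and write $\zeta=\ga(s)=(r_j,e_j)$. Then $r_j\to0$ and $|pe_j,v|\to0$.

Let $e$ be as in \eqref{eq_f}, so that $-e$ points from $\zeta$ towards $\xi$. Apply Lemma~\ref{lem_sector} at $\zeta$ and at $\xi$. Using $b_{-e}\geq-b_e$, we get
\begin{align*}
b_\xi&\geq\cos r_j\cdot b_\zeta-\sin r_j\cdot b_e\circ p_\zeta,\\
b_\zeta&\geq\cos r_j\cdot b_\xi+\sin r_j\cdot b_{pe_j}\circ p.
\end{align*}
Together with \eqref{eq_f}, this gives
\[f_s+\eps|x_0,\cdot|\ \geq\ b_e\circ p_\zeta\ \geq\ \cos r_j\cdot b_{pe_j}\circ p-\sin r_j\cdot b_\xi.\]
Replace $f_s$ by the $\eps$-close horizontal function and let $j\to\infty$ to obtain \eqref{eq_end}.

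\emph{Step 3. A compressing line.}

Among the numbers $t_j$, fix $t\leq\min\{\eps,\la,r,t_0\}$ such that $\la_t\leq\min\{\la,\eps^3\}$ on $\Om$. Fix $u_0\in\Om$, put $\theta=\sqrt\eps\,t$, and let $\zeta^*$ be the point $(\theta,u_0)$ at infinity of $F$. The curve given by (S4) for $F$, $t$ and $u_0$ is almost a geodesic. So it contains a point $\zeta'\in M$ with $|\zeta',\zeta^*|\leq\eps t$.

For a large number $S$, put $x=F(S,0)$ and $a=F(0,-S\tan\theta\cdot u_0)$. Then $x$ lies on the ray $a\zeta^*$. Apply \eqref{eq_unif} to $a$, the pair $\xi,\zeta'$ and a sufficiently small open subset of $U'$. We obtain $g\in G$ with
\[|go,a|\leq D,\qquad g^{-1}\xi\in U',\qquad \angle_z(\xi,\zeta')\leq\eps t\ \text{ for all }z\in\bar B_C(go),\]
where $D$ does not depend on $S$. Choose a line $c$ from some $\eta$ to $\xi$ with $z=c(0)\in\bar B_C(go)$. Then $\angle_z(\eta,\zeta^*)\geq\pi-2\eps t$. So $b_\eta$ has slope at least $\cos(2\eps t)$ along $z\zeta^*$. The ray $a\zeta^*$ stays within distance $D+C$ of this ray. By convexity of $b_\eta$, we can fix $S$ so large that
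\begin{equation}\label{eq_eta}
\angle_x(\eta,\zeta^*)\geq\pi-3\eps t.
\end{equation}

\emph{Step 4. A family of curves along $c$.}

For $v\in\Om$, choose a sheet of $H^v$ based in $\bar B_C(z)$ with axis parallel to $c$. Let $e_v\in\geo Y_c$ be the direction $u(v)$ of this sheet. By \eqref{eq_end} and (S1), $|pe_v,v|=O(\sqrt\eps)$. Let $\ga_v$ be the curve in $M(c)$ given by (S4) for $t$ and $u(v)$, and put $\zeta_v=\ga_v(t)$. Lemma~\ref{lem_curve} applies to $\ga_v$, after translation by $g^{-1}$.

We have $|\zeta_v,(t,e_v)|\leq\eps t$, and $p$ is isometric on $Y_c$. Hence
\begin{equation}\label{eq_cont}
|\zeta_v,\zeta_{v'}|\leq t\,\big(|v,v'|+O(\sqrt\eps)\big).
\end{equation}
Moreover, $|\eta,\zeta_v|\leq\pi-(1-\eps)t$. So \eqref{eq_eta} and monotonicity of angles give
\begin{equation}\label{eq_angles}
\begin{aligned}
\angle_x(\zeta_v,\zeta^*)&\geq(1-4\eps)t,\\
\angle_{F(T,0)}(\zeta_v,\xi)&\geq(1-4\eps)t-\theta\quad\text{for }T\geq S.
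\end{aligned}
\end{equation}

For a function $f$ and a time $T$, define $\nabla_Tf\in\R^m$ as the vector with coordinates
\[\tfrac1R\big(f(F(T,0))-f(F(T,R\mathbf e_i))\big),\]
where $\mathbf e_1,\ldots,\mathbf e_m$ is the standard basis. Put
\[\Psi(v,T)=\tfrac1t\,\nabla_T\,b_{\zeta_v}.\]
This is continuous in $T$, and \eqref{eq_cont} controls its dependence on $v$.

\emph{Step 5. For all $T\geq S$, the vector $\Psi(v,T)$ is $O(\eps^{1/4})$-close to $\Om$.}

Let $f_s$ be the derivatives along $\ga=\ga_v$. Put $q_s=\nabla_Tf_s$ and $Q_s=\int_0^sq_{s'}\,ds'$, so that $\Psi(v,T)=Q_t/t$. Call $s$ \emph{regular} if it avoids the exceptional set in Lemma~\ref{lem_curve}. By \eqref{eq_tube}, for regular $s$ the vector $q_s$ is $O(\eps)$-close to $\Om$, and
\[f_s(F(T,0))-f_s(F(T,y))=\<q_s,y\>+O(\eps R)\quad\text{for }|y|\leq R.\]
By integration, for all $s$,
\begin{equation}\label{eq_lin}
b_{\ga(s)}(F(T,0))-b_{\ga(s)}(F(T,y))=\<Q_s,y\>+O(\eps tR).
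\end{equation}
It suffices to prove $|Q_t|\geq(1-O(\sqrt\eps))t$. Indeed, an average of unit vectors which has almost unit length is close to one of them.

Put $L=\sqrt\eps\,R/t$ and $w_s=f_s(F(T+L,0))-f_s(F(T,0))$. The map $(b_{\ga(s)},f_s)$ is 1-Lipschitz, and $b_{\ga(s)}$ has slope at most $-\cos t$ along the axis of $F$. Hence $|w_s|\leq tL$.

For regular $s$, compare the points $F(T,Rq_s/|q_s|)$ and $F(T+L,0)$, whose squared distance is $L^2+R^2$. From the first to the second, $b_{\ga(s)}$ drops by at least $L\cos t-R\<Q_s,q_s\>-O(\eps tR)$, and $f_s$ grows by at least $R+w_s-O(\eps R)$. The Lipschitz inequality yields
\[w_s\leq L\<Q_s,q_s\>+O(\eps R).\]
Integrate over $[0,t]$; the non-regular parameters contribute $O(\eps t^2L)$. The integral of $w_s$ is the increment of $b_{\zeta_v}-b_\xi$ from $F(T,0)$ to $F(T+L,0)$. This is at least $L(1-\cos\alpha)$, where $\alpha=\angle_{F(T,0)}(\zeta_v,\xi)$. Thus
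\[1-\cos\alpha\leq\tfrac12|Q_t|^2+O(\sqrt\eps\,t^2).\]
Now the claim follows from \eqref{eq_angles}.

\emph{Step 6. The two ends of the homotopy.}

Along the sequence from Lemma~\ref{lem_ap}(1), the points $g_k\zeta_v$ converge to a point within distance $\eps t$ of $(t,pe_v)\in\geo P(c_0)$. Therefore
\begin{equation}\label{eq_late}
\lim_k\Psi(v,T_k)=v+O(\sqrt\eps).
\end{equation}

On the other hand, put $S'=S+R\cot\theta$. The point $F(S',Ru_0)$ lies on the ray $x\zeta^*$ at distance $R/\sin\theta$ from $x$. By \eqref{eq_angles}, $b_{\zeta_v}$ has slope at least $-\cos((1-4\eps)t)$ on this ray. On the axis of $F$ it has slope at most $-\cos t$. Hence
\begin{align*}
b_{\zeta_v}(F(S',0))-b_{\zeta_v}(F(S',Ru_0))&\leq\frac R{\sin\theta}\big(\cos((1-4\eps)t)-\cos\theta\cos t\big)\\
&=O(\sqrt\eps\,tR).
\end{align*}
By \eqref{eq_lin}, this means
\begin{equation}\label{eq_early}
\<\Psi(v,S'),u_0\>\leq O(\sqrt\eps)\quad\text{for all }v\in\Om.
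\end{equation}

Interpolate the values of $\Psi$ on a finite $\eps$-net of $\Om$ by a partition of unity. By \eqref{eq_cont} this changes $\Psi$ by $O(\sqrt\eps)$. If $\eps$ is small, Step 5 allows us to compose with the nearest point projection to $\Om$. We obtain a continuous map $\Om\times[S',\infty)\to\Om$. By \eqref{eq_late}, it is close to the identity at some time $T_k$, hence homotopic to it. By \eqref{eq_early}, it misses $u_0$ at time $S'$. This contradicts the homotopy invariance of the degree mod $2$ on the component of $\Om$ containing $u_0$.
\end{proof}

\section{Proofs of the main results}\label{sec_final}

\begin{proof}[Proof of Theorem~\ref{thm_B}]
If $M$ had no isolated point, then Propositions~\ref{prop_bal} and~\ref{prop_notbal} would contradict each other.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_A}]
By Proposition~\ref{prop_prox} we may assume that there is a proximal set $M$. If $M$ is a single point, then this point is fixed. Otherwise Theorem~\ref{thm_B} and Proposition~\ref{prop_pingpong} provide a non-abelian free subgroup.
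\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\Ga$ act geometrically on $X$. By cocompactness we may replace $X$ by a minimal non-empty closed convex $\Ga$-invariant subset. Let $X=\R^d\times X'$ be the splitting with maximal Euclidean factor. It is preserved by all isometries, and the Clifford translations of $X$ are the translations of $\R^d$ \cite[Theorem~II.6.15]{BH}. The image $G$ of $\Ga$ in $\Isom(X')$ is cocompact and preserves no proper non-empty closed convex subset.

If $X'$ is bounded, then it is a point, and $\Ga$ is virtually abelian by Bieberbach's theorem. So assume that $X'$ is unbounded and apply Theorem~\ref{thm_A} to $G$. A free subgroup of $G$ lifts to $\Ga$. It remains to exclude the other two alternatives.

The Tits boundary of $X'$ is finite-dimensional \cite[Theorem~C]{Kl}, and $\Isom(X')$ preserves no proper non-empty closed convex subset. By \cite[Proposition~1.5]{CM}, no proper closed convex subset of such a space has full ideal boundary. So if $X'$ were in a bounded neighborhood of a parallel set, it would equal this parallel set and split off a line. This contradicts the choice of $d$.

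Finally, suppose that $\Ga$ fixes a point $\xi\in\geo X'$. We use a standard argument, cf.~\cite{AB}. Choose $\ga_k\in\Ga$ such that $\ga_ko\to\xi$ within bounded distance of a ray. For each element $s$ of a finite generating set, the conjugates $\ga_k^{-1}s\ga_k$ move $o$ by a bounded amount. After passing to a subsequence, they are independent of $k$. Then the elements $\ga_k\ga_1^{-1}$ are central. The set on which a central element has minimal displacement is non-empty, closed, convex and $\Ga$-invariant, hence all of $X$. So these elements are Clifford translations, and $\xi\in\geo\R^d$. This contradiction completes the proof.
\end{proof}

\end{document}
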